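# The Calderón problem below Lipschitz regularity: a reconstruction formula in $H^1$ and stable recovery in $C^\alpha$ for every $\alpha>1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. Caro, García-Ferrero and Rogers reconstructed Lipschitz conductivities on Lipschitz domains from the Dirichlet-to-Neumann map. We give an explicit reconstruction formula for all uniformly elliptic conductivities in $H^1$. We also prove uniqueness, logarithmic stability and convergence of a reconstruction scheme in $C^\alpha$ for every $\alpha>1/2$. Uniqueness had been proved for $\alpha>\sqrt3-1$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded Lipschitz domain. A *conductivity* is a measurable scalar function $\sigma$ bounded above and below by positive constants. Its Dirichlet-to-Neumann map $\Lambda_\sigma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is given by
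$$\langle\Lambda_\sigma u,v\rangle=\int_\Omega\sigma\nabla u\cdot\nabla v,\qquad u,v\in H^1(\Omega),\quad \nabla\cdot(\sigma\nabla u)=0 .$$
Pairings $\langle\cdot,\cdot\rangle$ are bilinear. We write $B_R=\{|x|<R\}$, $e_\zeta(x)=e^{\zeta\cdot x}$ and $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. After a dilation, $\overline\Omega\subset B_{1/2}$.

### 1.1 Previous results

**Reconstruction.** The method is due to Nachman [Na] and Novikov [No]. García and Zhang [GZ] extended it to $C^1$ conductivities, and Caro, García-Ferrero and Rogers [CGR] to all Lipschitz conductivities. Tarikere [T] treated conductivities in $H^{3/2,2n}$ that equal one near the boundary. An obstacle to reaching $W^{1,n}$ is pointed out in [CGR]: the special solutions are controlled only at certain frequencies, and one does not know which.

**Uniqueness.** Following [SU, HT], uniqueness was proved for Lipschitz conductivities in [CR]. It was proved for $W^{1,n}$ by Haberman [H] when $n=3,4$, and by Chen, Jiang, Liu and Tao [CJLT1] in higher dimensions. M. Liu [L] proved it in $C^\alpha$ for $n=3$ and $\alpha>0.8146\ldots$

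The best results I know are in [CJLT2]: uniqueness in $H^1$, and in $C^\alpha$ for $\alpha>\sqrt3-1\approx0.732$. That paper also announces, without proof, the range $\alpha>11/16$ for $n=3$. Counterexamples are given for bounded measurable conductivities in [O1], and for $W^{s,p}$ with $sp<1/2$ in [CJLT2].

**Stability.** Alessandrini's logarithmic estimate [A] was extended to $C^{1,\epsilon}$ in [CGRe]; see also [T]. A logarithmic modulus is unavoidable [M].

### 1.2 A formula for $H^1$ conductivities

Let $\sigma\in H^1(\Omega)$ be a conductivity. Section 2 computes from $\Lambda_\sigma$ the exterior values of an $H^1_{\rm loc}$ extension equal to $1$ outside $B_1$. It also computes the Dirichlet-to-Neumann map $\Lambda^R_\sigma$ of this extension on $B_R$. Put $\Lambda=\Lambda^R_\sigma-\Lambda_1^R$ with $R=2$, and
$$h=\tfrac12\log\sigma,\qquad q=\Delta h+|\nabla h|^2 .$$

For $k\in\mathbb R^n\setminus\{0\}$ let
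$$p_k(\xi)=|\xi|^2-2ik\cdot\xi-|k|^2,\qquad \Sigma_k=\{\eta\in\mathbb R^n:\eta\perp k,\ |\eta|=|k|\}.$$
Let $\mathbf S_k$ be the single layer operator on $\partial B_2$ built from Faddeev's fundamental solution $\Gamma_k=e_k\mathcal F^{-1}(1/p_k)$ of $-\Delta$. When $I+\mathbf S_k\Lambda$ is invertible, let $t_k$ be the operator on $L^2(\Sigma_k)$, with surface measure, whose kernel is
$$t_k(\eta',\eta)=\big\langle\Lambda(I+\mathbf S_k\Lambda)^{-1}e_{k+i\eta},\,e_{-k-i\eta'}\big\rangle .$$
This is the usual scattering amplitude. We damp its large singular values by setting
$$t_k^\delta=t_k(I+\delta\, t_k^*t_k)^{-1}.$$
Let $\mathbb E_T$ be the average over $k=\tau\theta$, with $\tau$ uniform in $[T,2T]$ and $\theta$ uniform in $S^{n-1}$.

**Theorem A.** *Let $\sigma\in H^1(\Omega)$ be a conductivity.*

1. *For almost every $k$, the operator $I+\mathbf S_k\Lambda$ is invertible on $H^{1/2}(\partial B_2)$.*
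2. *For every real $\varphi\in C_c^\infty(\mathbb R^n)$,*
$$\langle q,\varphi\rangle=\frac{(2\pi)^{1-n}}{n-2}\lim_{\delta\downarrow0}\limsup_{T\to\infty}\ \operatorname{Re}\,\mathbb E_T\bigg[\frac1{|\Sigma_k|}\iint_{\Sigma_k\times\Sigma_k} t^\delta_k(\eta',\eta)\,|\eta-\eta'|^2\hat\varphi(\eta-\eta')\,d\eta\,d\eta'\bigg].$$
3. *Every minimising sequence of the quadratic functional $\int|\nabla v|^2+\langle q,v^2\rangle$ on $1+C_c^\infty(B_2;\mathbb R)$ converges to $\sigma^{1/2}$ in $L^2(B_2)$.*

Thus the hypothesis $\nabla\sigma\in L^\infty$ of [CGR] is replaced by $\nabla\sigma\in L^2$, in every dimension. Uniqueness in this class is due to [CJLT2]. The reconstruction is new.

### 1.3 Hölder conductivities

For $E\ge1$, let $\mathcal C(\alpha,E)$ be the set of $\sigma\in C^\alpha(\overline\Omega)$ with $E^{-1}\le\sigma\le E$ and Hölder seminorm $[\sigma]_\alpha\le E$.

**Theorem B.** *Let $1/2<\alpha\le1$. There are $C,c>0$, depending only on $n,\Omega,\alpha,E$, with the following property. If $\sigma_1,\sigma_2\in\mathcal C(\alpha,E)$, $0<\varepsilon\le1/2$ and $\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|\le\varepsilon$, then*
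$$\|\sigma_1-\sigma_2\|_{L^\infty(\Omega)}\le C\,|\log\varepsilon|^{-c}.$$
*In particular, $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$ implies $\sigma_1=\sigma_2$.*

The uniqueness statement improves both the proved and the announced ranges of [CJLT2]. As far as I know, the stability estimate is new even for Lipschitz conductivities.

Theorem B gives a reconstruction scheme that tolerates noise. Choose a finite $N^{-1/\alpha}$-dense set $Z\subset\overline\Omega$. Let $\mathcal F_N\subset\mathcal C(\alpha,E)$ be the finite family
$$\gamma(x)=\min\Big\{E,\ \min_{p\in Z}\big(c_p+E|x-p|^\alpha\big)\Big\},\qquad c_p\in N^{-1}\mathbb Z\cap[E^{-1},E+1].$$

**Corollary C.** *Let $1/2<\alpha\le 1$, $\sigma\in\mathcal C(\alpha,E)$, $N\ge2$ and $\|\widetilde\Lambda-\Lambda_\sigma\|\le1/N$. If $\gamma_N$ minimises $\|\Lambda_\gamma-\widetilde\Lambda\|$ over $\mathcal F_N$, then $\|\gamma_N-\sigma\|_\infty\le C(\log N)^{-c}$.*

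*Proof.* The choice $c_p=\lceil N\sigma(p)\rceil/N$ gives $\|\gamma-\sigma\|_\infty\le(1+2E)/N$, so $\|\Lambda_\gamma-\Lambda_\sigma\|\le C/N$. Hence $\|\Lambda_{\gamma_N}-\Lambda_\sigma\|\le C/N$, and Theorem B applies. ∎

This scheme is a finite search, not a closed formula like Theorem A. I do not treat $\alpha\le1/2$.

### 1.4 Methods and credit

Theorem A uses the averaging of Haberman and Tataru [HT]. It also uses the idea of [CJLT1, CJLT2] of discarding $o(T^{n-2})$ dimensions and estimating the rest in trace norm. The new point is that damping removes the effect of these unknown dimensions using only the data.

Theorem B uses a different method. We construct a kernel $K(x,y)$ that, off the diagonal and up to very small errors, solves one conductivity equation in $x$ and the other in $y$. The difference of the two equations is ultrahyperbolic. We use it to show that $K$ is hardly more singular than a Green function, and this forces the conductivities to agree.

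The kernel is an analogue of the classical transmutation kernels. As I recall, a mixed Green kernel also appears in the work [O2] on smooth anisotropic metrics; no result from there is used. The device of dividing by a mollified coefficient and using a Carleman estimate in a negative norm is taken from the unique continuation theorem of [L].

We freely use local boundedness and interior $C^{1,\alpha}$ estimates for divergence form equations with $C^\alpha$ coefficients [GT, Theorems 8.17 and 8.32].

## 2. Reduction to a ball

We recover the boundary values as in [CJLT2, Proposition 2.7]; see also [B]. Let $x\in\partial\Omega$, and let $y_r$ lie on the axis of an exterior cone at $x$, with $|y_r-x|=r$. Put $U_r=|\cdot-y_r|^{2-n}$.

Let $\nu_r$ be the probability measure on $\Omega$ with density proportional to $|\nabla U_r|^2$. This density is at most $Cr^{n-2}(r+|y-x|)^{2-2n}$. If $u$ has the same trace as $U_r$, then $\int_\Omega\nabla u\cdot\nabla U_r=\int_\Omega|\nabla U_r|^2$. Cauchy–Schwarz and the Dirichlet principle therefore give
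$$\Big(\int\sigma^{-1}d\nu_r\Big)^{-1}\le\frac{\langle\Lambda_\sigma U_r,U_r\rangle}{\|\nabla U_r\|_{L^2(\Omega)}^2}\le\int\sigma\,d\nu_r .\tag{2.1}$$
Both bounds tend to $\sigma(x)$ as $r\to0$ whenever $t^{-n}\int_{\Omega\cap B(x,t)}|\sigma-\sigma(x)|\to0$ as $t\to0$. This holds at every $x$ if $\sigma$ is continuous. If $\sigma\in H^1$, it holds at almost every $x\in\partial\Omega$, with $\sigma(x)$ the trace [EG, §5.3].

For Theorem A, extend $\sigma$ harmonically to $B_1\setminus\overline\Omega$ with value $1$ on $\partial B_1$, and by $1$ outside $B_1$.

For Theorem B, define $\sigma$ outside $\Omega$ by
$$1-\chi+\chi\min\Big\{E,\min_{p\in\partial\Omega}\big(\sigma(p)+E|\cdot-p|^\alpha\big)\Big\},$$
where $\chi\in C_c^\infty(B_1;[0,1])$ equals $1$ on $B_{1/2}$. These extensions are uniformly positive and bounded in $C^\alpha(\mathbb R^n)$. Since $|U_r|\le C|\nabla U_r|$ on $\Omega$, (2.1) gives $|\sigma_1-\sigma_2|\le C\varepsilon$ on $\partial\Omega$, and hence everywhere outside $\Omega$.

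In both cases, for $R\ge1$ and real $f$,
$$\langle\Lambda^R_\sigma f,f\rangle=\min\Big\{\int_{B_R\setminus\Omega}\sigma|\nabla v|^2+\langle\Lambda_\sigma v,v\rangle:\ v\in H^1(B_R),\ v|_{\partial B_R}=f\Big\}.$$
By polarisation this computes $\Lambda_\sigma^R$ from $\Lambda_\sigma$. In the setting of Theorem B it also gives
$$\|\Lambda^R_{\sigma_1}-\Lambda^R_{\sigma_2}\|\le C\varepsilon\qquad(R=1,5).\tag{2.2}$$

## 3. Proof of Theorem A

In this section $B=B_2$, and constants may depend on $\sigma$.

### 3.1 Parts 1 and 3

If $u$ solves the conductivity equation and $w$ is harmonic in $B$, then $\langle\Lambda u,w\rangle=\int_{B_1}(\sigma-1)\nabla u\cdot\nabla w$. By interior estimates for $w$, the operator $\Lambda$ is compact.

Let $\Gamma_0$ be the Newtonian kernel. By scaling,
$$\Gamma_{\tau\theta}(x)=\Gamma_0(x)+\tau^{n-2}H_\theta(\tau x),$$
where $H_\theta=\Gamma_\theta-\Gamma_0$ is harmonic on $\mathbb R^n$ and so extends to an entire function. Thus $\tau\mapsto\mathbf S_{\tau\theta}\Lambda$ extends to an entire family of compact operators.

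The inverse of $\mathbf S_0$ is the sum of the interior and exterior Dirichlet-to-Neumann maps of the Laplacian. Hence $I+\mathbf S_0\Lambda=\mathbf S_0(\Lambda^R_\sigma+\Lambda^{\rm ext})$ with $R=2$, and the second factor is coercive. By the analytic Fredholm theorem, invertibility fails only for a discrete set of $\tau$ on each ray. The exceptional set is closed in $\mathbb R^n\setminus\{0\}$, so it is null by Fubini's theorem. This proves part 1.

The functional in part 3 equals
$$\int|\nabla v-v\nabla h|^2=\int\sigma|\nabla(\sigma^{-1/2}v)|^2 .$$
It tends to zero along mollifications of $\sigma^{1/2}$. By Poincaré's inequality it is at least $c\|v-\sigma^{1/2}\|_{L^2(B)}^2$. This proves part 3.

### 3.2 The Born approximation holds up to small rank

Let $Q_k[f]$ be the operator on $L^2(\Sigma_k)$ with kernel $\hat f(\eta'-\eta)$. For $f\in L^1$ it is an integral of rank one operators, so
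$$\|Q_k[f]\|_{\rm tr}\le|\Sigma_k|\,\|f\|_{L^1}.\tag{3.1}$$

**Proposition 3.1.** *For almost every $k$ with $T\le|k|\le2T$ we can write*
$$t_k=Q_k[q]+t'_k+t''_k,\qquad\|t_k'\|_{\rm tr}+\operatorname{rank}t_k''\le\mu_k,$$
*where $\mathbb E_T\,\mu_k=o(T^{n-2})$ as $T\to\infty$.*

*Proof.* **Step 1: a smoothed Liouville transformation.** Let $H$ be the mollification of $h$ at scale $1/T$ by a radial, compactly supported mollifier. Put $d=h-H$ and $f_T=\min(|\nabla h|^2,T^{1/2})$. Then
$$|d|+T^{-1}|\nabla H|+T^{-2}|\Delta H|\le C,$$
and both $f_T$ and $|\nabla H|^2$ tend to $|\nabla h|^2$ in $L^1$. For $v,w\in H^1(B)$,
$$\int_B\sigma\nabla(e^{-H}v)\cdot\nabla(e^{-H}w)=\int_B\nabla v\cdot\nabla w+\mathcal V(v,w),\tag{3.2}$$
where
$$\mathcal V(v,w)=\int(\Delta H+|\nabla H|^2)vw+(e^{2d}-1)(\nabla v-v\nabla H)\cdot(\nabla w-w\nabla H).$$

Put $\mathsf Dv=(Tv,\nabla v)$. Then $\mathcal V(e_kv,e_{-k}w)=\int V\mathsf Dv\cdot\mathsf Dw$, where the matrix $V$ is uniformly bounded and compactly supported in $B$. Split $V=V_1+V_2$, with
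$$V_1\mathsf Dv\cdot\mathsf Dw=(\Delta H+f_T)vw+2d\,(\nabla v+kv)\cdot(\nabla w-kw).$$
The remainder satisfies
$$|V_2|\le C\big(d^2+T^{-1}|d||\nabla H|+T^{-2}\big||\nabla H|^2-f_T\big|\big).$$

The entries of $V_1$ are linear combinations, with bounded constant coefficients, of the three functions $g=d,\ T^{-2}\Delta H,\ T^{-2}f_T$. These functions do not depend on $k$, and each satisfies
$$\int|\hat g(\ell)|^2\Big(1+\frac T{|\ell|}\Big)d\ell=o(T^{-2}).\tag{3.3}$$
For the first two, use $|\hat g|\le C\min(1,|\ell|^2/T^2)|\hat h|$, the hypothesis $h\in H^1$, and dominated convergence. For the third, use $\|f_T\|_2^2\le CT^{1/2}$ and $\|\hat f_T\|_\infty\le C$.

In particular $\|d\|_2=o(1/T)$. So $\beta=|V_1|+|V_2|^{1/2}$ satisfies, uniformly in $k$,
$$|V|\le C\beta,\qquad\|\beta\|_2^2=o(T^{-2}).\tag{3.4}$$

**Step 2: the volume equation.** Fix $\phi\in L^2(\Sigma_k)$. Put $v_0=\int_{\Sigma_k}e_{i\eta}\,\phi(\eta)\,d\eta$ and $\mathcal E\phi=1_B\mathsf Dv_0$. Let $u$ be the solution of the conductivity equation in $B$ with trace $(I+\mathbf S_k\Lambda)^{-1}(e_kv_0)$. Put $\tilde u=e^Hu$ and $\omega=\mathcal V(\tilde u,\cdot)$. The distribution $\omega$ has compact support in $B$.

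By (3.2), $\Delta\tilde u=\omega$ in $B$, and $\langle\Lambda u,w\rangle=\langle\omega,w\rangle$ for harmonic $w$. Taking $w=\Gamma_k(x-\cdot)$ with $|x|>2$ and passing to the trace gives $\mathbf S_k\Lambda u=\Gamma_k*\omega$ on $\partial B$. So the harmonic function $\tilde u+\Gamma_k*\omega$ has trace $e_kv_0$, and therefore equals $e_kv_0$ in $B$.

In terms of $\psi=V\mathsf D(e_{-k}\tilde u)$, we have shown that
$$\psi=V(\mathcal E\phi-\mathcal G\psi),\qquad t_k\phi=\mathcal E^*\psi.\tag{3.5}$$
Here $\mathcal G=\mathsf D\,p_k^{-1}\mathsf D^*$, with $p_k^{-1}$ acting as a Fourier multiplier.

**Step 3: eliminating high frequencies.** Let $\mathcal H$ be the space of $H^1(\mathbb R^n)$ functions with Fourier support in $|\xi|\ge C_0T$. On $\mathcal H$ consider the sesquilinear form $(p_kw,w')+(V\mathsf Dw,\mathsf Dw')$. Its real part at $w'=w$ is at least
$$\int e^{2d}|\nabla w|^2-CT\|w\|_2\|\nabla w\|_2-CT^2\|w\|_2^2\ge c\|\mathsf Dw\|_2^2,$$
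provided $C_0$ is a large fixed constant. By Lax–Milgram, for each $\Psi\in L^2$ there is a unique $w\in\mathcal H$ for which the form equals $(\Psi,\mathsf Dw')$ for all $w'\in\mathcal H$. The operator $\mathcal N\Psi=\mathsf Dw$ is uniformly bounded on $L^2$.

Write $\mathcal G=\mathcal G_{\rm hi}+YJY$. Here $\mathcal G_{\rm hi}$ is the part with $|\xi|\ge C_0T$, the multiplier $Y$ has symbol
$$y(\xi)=T|p_k(\xi)|^{-1/2}1_{|\xi|<C_0T},$$
and $J$ is a uniformly bounded multiplier. Note that $\int y^2\le CT^n$, so $Y1_B$ is Hilbert–Schmidt.

If $\psi+V\mathcal G_{\rm hi}\psi=\Psi$, then the high frequency part of $p_k^{-1}\mathsf D^*\psi$ solves the variational problem above. So $\mathcal G_{\rm hi}\psi=\mathcal N\Psi$. With $W=V-V\mathcal NV$ and $\zeta=Y\psi$, (3.5) therefore gives $\psi=W(\mathcal E\phi-YJ\zeta)$. Hence
$$(I+YWYJ)\zeta=YW\mathcal E\phi,\qquad t_k\phi=\mathcal E^*W\mathcal E\phi-\mathcal E^*WYJ\zeta .\tag{3.6}$$

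By (3.4), $W=V_1+\beta\mathcal N'\beta$ with $\|\mathcal N'\|\le C$, and
$$\|\beta Y\|_{\rm HS}^2+\|\beta\mathcal E\|_{\rm HS}^2\le CT^n\|\beta\|_2^2=o(T^{n-2}).\tag{3.7}$$

**Step 4: averaging.** We claim that
$$\mathbb E_T\big(\|YV_1Y\|_{\rm HS}^2+\|YV_1\mathcal E\|_{\rm HS}^2+\|\mathcal E^*V_1Y\|_{\rm HS}^2\big)=o(T^{n-2}).\tag{3.8}$$
Write the kernels on the Fourier side and use (3.3). It then suffices to show that, for $\ell\ne0$,
$$\mathbb E_T\Big[T^2\!\int_{\Sigma_k}y(\eta+\ell)^2d\eta+\int y(\xi)^2y(\xi+\ell)^2d\xi\Big]\le\frac{CT^{n+1}}{|\ell|}.\tag{3.9}$$

Let $(\theta,\vartheta)$ be a uniformly random orthonormal pair, and let $\tau$ be uniform in $[T,2T]$. For every $b\in\mathbb C$,
$$\mathbb E\,|b+2\tau(\vartheta-i\theta)\cdot\ell|^{-1}\le C/(T|\ell|).\tag{3.10}$$
Indeed, rotating the pair in its own plane multiplies $\vartheta-i\theta$ by a uniform phase $e^{i\gamma}$. The point $\tau e^{i\gamma}$ has planar density at most $CT^{-2}$. So the left side is at most $CT^{-1}\mathbb E|\Pi\ell|^{-1}\le C/(T|\ell|)$, where $\Pi$ projects onto the plane of the pair.

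Since $p_k(\eta+\ell)=|\ell|^2+2(\eta-ik)\cdot\ell$ for $\eta\in\Sigma_k$, this bounds the first term of (3.9).

For the second term put $Z=p_k(\xi+\ell)-p_k(\xi)=|\ell|^2+2(\xi-ik)\cdot\ell$. Then
$$|p_k(\xi)p_k(\xi+\ell)|^{-1}\le|Z|^{-1}\big(|p_k(\xi)|^{-1}+|p_k(\xi+\ell)|^{-1}\big).$$
The two summands are exchanged by a translation and $\ell\mapsto-\ell$, so we treat the first. Write $\xi=\tau(\xi_1\theta+\xi_2\vartheta)$ with $\xi_2>0$ and $\xi_1^2+\xi_2^2\le C_0^2$. Comparing real and imaginary parts gives
$$|Z|\ge c\,\xi_2\,\big||\ell|^2/\xi_2+2\tau(\vartheta-i\theta)\cdot\ell\big|.$$
By (3.10), the contribution to (3.9) is at most
$$\frac{CT^{n+1}}{|\ell|}\iint_{\xi_1^2+\xi_2^2\le C_0^2,\ \xi_2>0}\frac{\xi_2^{n-3}\,d\xi_1d\xi_2}{|\xi_1^2+\xi_2^2-1-2i\xi_1|}.$$
The integral is finite, which proves (3.8).

**Step 5: the decomposition.** Let $\mu$ be the sum of the five squared Hilbert–Schmidt norms in (3.7) and (3.8), before averaging. Consider
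$$X_1=\mathcal E^*WYJ,\qquad X_2=YWYJ,\qquad X_3=YW\mathcal E .$$
Each is the sum of an operator with squared Hilbert–Schmidt norm at most $C\mu$ and an operator with trace norm at most $C\mu$. Separate off the singular values above $1/4$ in both summands. This gives $X_i=X_i'+X_i''$, with
$$\|X_i'\|\le\tfrac12,\qquad\|X_i'\|_{\rm HS}^2+\operatorname{rank}X_i''\le C\mu .$$

By (3.6), $\zeta=(I+X_2')^{-1}(X_3\phi-X_2''\zeta)$, and $\zeta$ is linear in $\phi$. So, up to an operator of rank at most $C\mu$, the operator $t_k$ equals
$$\mathcal E^*V_1\mathcal E+(\beta\mathcal E)^*\mathcal N'(\beta\mathcal E)-X_1'(I+X_2')^{-1}X_3' .$$
The last two terms have trace norm at most $C\mu$.

Finally, $(k+i\eta)\cdot(-k-i\eta')=-|\eta-\eta'|^2/2$ on $\Sigma_k\times\Sigma_k$. Hence
$$\mathcal E^*V_1\mathcal E=Q_k[\Delta H+f_T+\Delta d]=Q_k[\Delta h+f_T].$$
By (3.1), this differs from $Q_k[q]$ by $o(T^{n-2})$ in trace norm. ∎

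### 3.3 Part 2

The map $t\mapsto t^\delta=t(I+\delta t^*t)^{-1}$ satisfies
$$\|t^\delta-s^\delta\|_{\rm tr}\le\min\{\|t-s\|_{\rm tr},\ 2\delta^{-1/2}\operatorname{rank}(t-s)\},\qquad\|t^\delta-t\|_{\rm tr}\le\delta^{1/2}\|t\|_{\rm HS}^2.\tag{3.11}$$
For the first inequality, pass to the self-adjoint operator $\begin{pmatrix}0&t\\t^*&0\end{pmatrix}$. Then use the resolvent identity, the formula
$$\frac x{1+\delta x^2}=\frac1{2\delta}\sum_\pm\frac1{x\pm i\delta^{-1/2}},$$
and the bound $\|t^\delta\|\le\frac12\delta^{-1/2}$. The second inequality follows by applying $\delta x^3/(1+\delta x^2)\le\delta^{1/2}x^2$ to the singular values.

For fixed $\eta\in\Sigma_k$ and $\tau=|k|$, the map $\eta'\mapsto s=|\eta'-\eta|$ pushes surface measure forward to
$$|S^{n-3}|\,s^{n-3}(1-s^2/4\tau^2)^{(n-4)/2}\,ds\quad\text{on }(0,2\tau).$$
By rotation invariance and $|S^{n-3}|/|S^{n-1}|=(n-2)/2\pi$, it follows that
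$$\mathbb E_T\frac1{|\Sigma_k|}\iint F(\eta'-\eta)\,d\eta\,d\eta'=\frac{n-2}{2\pi}\int F(\xi)\,\frac{w_T(\xi)}{|\xi|^2}\,d\xi,\tag{3.12}$$
where
$$w_T(\xi)=\frac1T\int_T^{2T}1_{2\tau>|\xi|}\Big(1-\frac{|\xi|^2}{4\tau^2}\Big)^{(n-4)/2}d\tau .$$
We have $0\le w_T\le2$, also for $n=3$, and $w_T\to1$ pointwise.

Given $\epsilon>0$, choose $f\in C_c^\infty$ with $\|f-|\nabla h|^2\|_1\le\epsilon$. Then $q'=\Delta h+f$ belongs to $\dot H^{-1}$, because $n\ge3$. By (3.12), $\mathbb E_T|\Sigma_k|^{-1}\|Q_k[q']\|_{\rm HS}^2\le C\|q'\|^2_{\dot H^{-1}}$. Proposition 3.1, (3.1) and (3.11) now give
$$\limsup_{T\to\infty}\mathbb E_T\,|\Sigma_k|^{-1}\|t_k^\delta-Q_k[q]\|_{\rm tr}\le2\epsilon+C\delta^{1/2}\|q'\|_{\dot H^{-1}}^2 .$$
So the left side tends to zero as $\delta\to0$.

By Schur's test, the kernel $|\eta-\eta'|^2\hat\varphi(\eta-\eta')$ defines an operator on $L^2(\Sigma_k)$ whose norm is bounded independently of $k$. We may therefore replace $t_k^\delta$ by $Q_k[q]$ in the formula of part 2. By (3.12), the resulting average tends to
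$$\frac{n-2}{2\pi}\int\hat q(\xi)\hat\varphi(-\xi)\,d\xi=(n-2)(2\pi)^{n-1}\langle q,\varphi\rangle .$$
This proves Theorem A. ∎

## 4. Tools for Theorem B

We may assume that $1/2<\alpha<1$ and that $\varepsilon$ is small. By Section 2, the conductivities belong to $C^\alpha(\mathbb R^n)$, equal $1$ outside $B_1$, and satisfy (2.2). Notation from Section 3 is now reused, and all constants are uniform over $\mathcal C(\alpha,E)$. Put
$$L_j=-\nabla\cdot\sigma_j\nabla,\qquad\nu=2-2\alpha\in(0,1).$$
The symbol $\Theta(t)$ denotes any function of the form $C\exp(Ct^\nu)$.

For $m\ge1$ let $\langle\xi\rangle_m=(m^2+|\xi|^2)^{1/2}$ and $\langle\xi\rangle=\langle\xi\rangle_1$. Let $\|w\|_{H_m^s}=\|\langle D\rangle_m^sw\|_2$, where $D=-i\nabla$.

**Multipliers.** With $\delta_hw=w(\cdot+h)-w$, we have
$$\|w\|^2_{H_m^{1/2}}\asymp m\|w\|_2^2+\int_{|h|<1/m}\|\delta_hw\|_2^2\,\frac{dh}{|h|^{n+1}}.\tag{4.1}$$
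For $1/2<\beta<1$, this and duality give
$$\|fw\|_{H_m^{\pm1/2}}\le C\big(\|f\|_\infty+m^{-\beta}[f]_\beta\big)\|w\|_{H_m^{\pm1/2}}.\tag{4.2}$$

**Division by a mollified coefficient.** Let $s\in C^\alpha$ be bounded and uniformly positive, and let $s_m$ be its mollification at scale $1/m$. For a vector field $Y$,
$$s_m^{-1}\nabla\cdot(sY)=\nabla\cdot Y+\nabla\cdot(bY)+\mathbf c\cdot Y,\qquad b=\frac s{s_m}-1,\quad\mathbf c=\frac{s\nabla s_m}{s_m^2}.\tag{4.3}$$
Both $f=b$ and $f=\mathbf c/m$ satisfy $\|f\|_\infty+m^{-\alpha}[f]_\alpha\le Cm^{-\alpha}$.

**Shifting Sobolev indices.** Fix a real, even, nonzero $\eta_0\in C_c^\infty(B_{1/2})$, and for $a>0$ put $\lambda_a=\langle\cdot\rangle^{-a}*\hat\eta_0^2$. Then $\lambda_a\asymp\langle\cdot\rangle^{-a}$ and $|\nabla\lambda_a|\le C\lambda_a$. The operator $\lambda_a(D/m)$ enlarges supports by at most $1/m$.

Let $Q=\lambda(D)$ be such an operator, or a product of two acting in different groups of variables. Then
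$$|\lambda(\xi+\theta)/\lambda(\xi)-1|\le Cm^{-1}\langle\theta\rangle^{C}.$$
Fourier inversion of $f\in C_c^\infty$ gives $\|QfQ^{-1}-f\|_{L^2\to L^2}\le C_f/m$.

Now let $P=P_2+mf_1\cdot\nabla+m^2f_0$, where $P_2$ has constant coefficients and $f_0,f_1$ are bounded in $C^\infty$ near a fixed compact set. For smooth $w$ supported in that set and large $m$, it follows that
$$\|PQw-QPw\|_2\le C\|Qw\|_{H^1_m}.\tag{4.4}$$

**Lemma 4.1.** *For $j=1,2$, all $k\in\mathbb R^n$, and all $w\in H_0^1(B_9)$ extended by zero,*
$$\|w\|_{H^1}\le\Theta(|k|)\,\|e_kL_j(e_{-k}w)\|_{H^{-1}(\mathbb R^n)}.$$

*Proof.* For bounded $k$ this follows from coercivity. Let $m=|k|$ be large. We convexify the weight, as in [CR]. Put
$$\varphi=k\cdot x+\tfrac M2|x|^2,\qquad M=M_0m^\nu\le m/20,$$
with $M_0$ to be chosen. The operator $P=e^\varphi\Delta e^{-\varphi}$ has symmetric part $\Delta+|\nabla\varphi|^2$ and skew part $-2\nabla\varphi\cdot\nabla-nM$. Their commutator is $4M(-\Delta+|\nabla\varphi|^2)$. Since $|\nabla\varphi|\ge m/2$ on $B_{10}$,
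$$\|Pv\|_2^2\ge M\|v\|_{H_m^1}^2\qquad(v\in C_c^\infty(B_{10})).$$

Take $v=\lambda_1(D/m)w$ with $w\in C_c^\infty(B_9)$, and absorb the error (4.4). This gives $M^{1/2}\|w\|_2\le C\|Pw\|_{H_m^{-1}}$. Consequently
$$\|w\|_{H^1_m}=\|(m^2-\Delta)w\|_{H_m^{-1}}\le\|Pw\|_{H_m^{-1}}+Cm\|w\|_2\le CmM^{-1/2}\|Pw\|_{H_m^{-1}}.$$
By (4.3) with $s=\sigma_j$,
$$\|Pw+s_m^{-1}e^\varphi L_j(e^{-\varphi}w)\|_{H_m^{-1}}\le Cm^{-\alpha}\|w\|_{H^1_m}.$$
Since $m^{1-\alpha}M^{-1/2}=M_0^{-1/2}$, this error is absorbed when $M_0$ is large. Removing the factors $s_m^{-1}$ and $e^{\pm M|x|^2/2}$, and passing to the usual Sobolev norms, costs at most $Cm^Ce^{CM}\le\Theta(m)$. We conclude by density. ∎

## 5. The mixed Green kernel

Set
$$\tau=\tfrac1{20}|\log\varepsilon|,\qquad\rho=\tau^{-(1-\nu)/2},\qquad\kappa=\nu/(1-\nu).$$
A quantity is *negligible* if it is at most $C_N\rho^N$ for every $N$. For example, $\Theta(\tau)e^{-c\tau\rho}$ is negligible, because $\tau\rho=\tau^{(1+\nu)/2}$.

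Let $G$ be the Green function of $L_1$ on $\mathbb R^n$. It is symmetric and satisfies $0<G(x,y)\le C|x-y|^{2-n}$ [LSW]. We also write $G$ for the corresponding operator.

**Proposition 5.1.** *On $\{|x|<4,\ |y|<7,\ |x-y|>\rho\}$ there is a real $C^{1,\alpha}$ function $K(x,y)$ with the following properties.*

(a) *$L_{2,x}K=\nabla_x\cdot f_2+g_2$ for each $y$, and $L_{1,y}K=\nabla_y\cdot f_1+g_1$ for each $x$. The functions $f_i,g_i$ have negligible $C^\alpha$ norms.*

(b) *$|K|+|\nabla K|\le C\exp(C|x-y|^{-\kappa})$.*

(c) *Where $|x|\ge3/2$, the difference $K-G$ is negligible in $C^{1,\alpha}$.*

(d) *Fix $\chi_*\in C_c^\infty(B_7)$ equal to $1$ on $B_6$. Then $\int\sigma_1(y)\nabla_yK\cdot\nabla\chi_*\,dy-1$ is negligible, uniformly in $x$.*

*Proof.* **Step 1: transfer of solutions.** For $u\in H^1(B_5)$, let $\mathcal Tu$ be the $L_2$-solution with the same trace. Suppose that $L_1u=0$, and extend $v=\mathcal Tu-u$ by zero. For $\varphi\in H^1(\mathbb R^n)$,
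$$\langle L_2v,\varphi\rangle=\langle(\Lambda^5_{\sigma_2}-\Lambda^5_{\sigma_1})u,\varphi\rangle+\int_{B_5}(\sigma_1-\sigma_2)\nabla u\cdot\nabla\varphi .$$
For $|k|\le\tau$ we have $\varepsilon e^{10|k|}\le1$. So Lemma 4.1 and (2.2) give
$$\|e_{-k}\mathcal Tu\|_{H^1(B_5)}\le\Theta(|k|)\,\|e_{-k}u\|_{H^1(B_5)}\qquad(|k|\le\tau).\tag{5.1}$$

Next replace $u$ inside $B_1$ by the $L_2$-solution with the same trace on $\partial B_1$, and call the result $\tilde u$. By (2.2), $\|L_2\tilde u\|_{H^{-1}(B_5)}\le C\varepsilon\|u\|_{H^1}$. The energy estimate for $\mathcal Tu-\tilde u$ gives
$$\|\mathcal Tu-u\|_{H^1(B_5\setminus\overline{B_1})}\le C\varepsilon\|u\|_{H^1(B_5)}.\tag{5.2}$$

**Step 2: weighted two-sided inverses.** This step is in the spirit of Nachman and Street [NS]. Let $L^k=e_{-k}L_1e_k$, whose transpose is $L^{-k}$. By Lemma 4.1 there is an operator $A_k:H^{-1}(\mathbb R^n)\to H^1(\mathbb R^n)$, of norm at most $\Theta(|k|)$, with $A_kL^kw=w$ for $w\in H_0^1(B_9)$. The transpose $A'$ of $A_{-k}$ satisfies $L^kA'f=f$ in $B_9$. The operator
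$$S_k=A_k+A'-A'L^kA_k$$
has both properties, and its norm is at most $\Theta(|k|)$.

On compactly supported distributions in $H^{-1}$, put $G_k=e_kS_ke_{-k}$ and $R_k=G-G_k$. Then $L_1R_kf=0$ in $B_9$, and $R_kL_1w=0$ for $w\in C_c^\infty(B_9)$.

**Step 3: kernels.** Let $|y|<8$ and $0<t\le1/4$. By local boundedness and the Riesz representation theorem, there is $\pi_{y,t}\in L^2(B(y,t))$ such that
$$\|\pi_{y,t}\|_2\le Ct^{-n/2},\qquad\int\pi_{y,t}\,u=u(y)$$
for every square integrable $L_1$-solution $u$ in $B(y,t)$. Define
$$R_k(\cdot,y)=R_k\pi_{y,t}\in H^1(B_5),\qquad K_k(\cdot,y)=\mathcal T[R_k(\cdot,y)].$$

Let $\ell$ be a bounded functional on $H^1(B_5)$. The functional $f\mapsto\ell(R_kf)$ is represented by a function $u_\ell\in H^1_{\rm loc}(B_9)$. Since $R_kL_1=0$, this function solves $L_1u_\ell=0$. Hence $\ell(R_k(\cdot,y))=u_\ell(y)$.

It follows that the kernels do not depend on $t$, and that $K_k$ solves the $L_1$ equation in $y$. By definition it solves the $L_2$ equation in $x$. It is locally bounded on $B_5\times B_8$, hence locally Lipschitz by the interior estimates in each variable. It therefore solves
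$$\nabla_{x,y}\cdot\big(\sigma_2(x)\sigma_1(y)\nabla_{x,y}K_k\big)=0,$$
and the interior $C^{1,\alpha}$ estimates apply jointly in $(x,y)$.

Now let $|x|\le9/2$, $|y|<8$, $|k|\le\tau$ and $t=1/(4+|k|)$. If $|k'-k|\le1$, then
$$\|e_{-k}G_{k'}\pi_{y,t}\|_{H^1(B_5)}\le\Theta(|k|)e^{-k\cdot y}.\tag{5.3}$$
Apply (5.1) to the $L_1$-solution $(G_{k'}-G_k)\pi_{y,t}$, and then local boundedness on $B(x,t)$. This gives the key estimate
$$|K_k-K_{k'}|(x,y)\le\Theta(|k|)\,e^{k\cdot(x-y)}\qquad(|k-k'|\le1).\tag{5.4}$$

We need two more estimates when $|k|=\tau$. Note that $G\pi_{y,t}=G(\cdot,y)$ outside $\overline{B(y,t)}$. If $|y|\ge6$, then $G_k\pi_{y,t}$ is itself an $L_1$-solution in $B_5$, and the same argument gives
$$|K_k(x,y)-\mathcal T[G(\cdot,y)](x)|\le\Theta(\tau)e^{k\cdot(x-y)}.\tag{5.5}$$
If $|x|\ge5/4$ and $|x-y|>\rho/2$, then $|x-y|>2t$. Applying (5.3) to $R_k-G$ and (5.2) to $K_k-R_k$, we get
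$$|K_k-G|(x,y)\le\Theta(\tau)\big(e^{k\cdot(x-y)}+\varepsilon e^{13\tau}\big).\tag{5.6}$$

**Step 4: gluing.** Choose finitely many unit vectors $\theta_i$ and a smooth partition of unity $\chi_i$ on $\mathbb R^n\setminus\{0\}$, homogeneous of degree zero, such that $\theta_i\cdot z\ge|z|/2$ on the support of $\chi_i$. Put $k_i=-\tau\theta_i$ and
$$K(x,y)=\sum_i\chi_i(x-y)K_{k_i}(x,y).$$
Let $U_i$ be the set where $|x-y|>\rho/2$ and $\theta_i\cdot(x-y)>|x-y|/4$.

On $U_i\cap U_j$, every $k$ in the segment $[k_i,k_j]$ satisfies $k\cdot(x-y)\le-\tau\rho/8$. Summing (5.4) along this segment shows that $K_{k_i}-K_{k_j}$ is negligible there. By interior estimates on balls of radius $c\rho$, it is negligible in $C^{1,\alpha}$ on the common support of $\chi_i$ and $\chi_j$. Now
$$L_{2,x}K=-\nabla_x\cdot\Big(\sigma_2\sum_iK_{k_i}\nabla\chi_i\Big)-\sigma_2\sum_i\nabla\chi_i\cdot\nabla_xK_{k_i}.$$
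Since $\sum_i\nabla\chi_i=0$, only the differences $K_{k_i}-K_{k_j}$ enter. The same holds in $y$, and (a) follows.

Summing (5.4) along $[0,k_i]$ and using $|K_0|\le C$, we get on $U_i$
$$|K_{k_i}|\le C\sum_{l\ge0}\exp\big(Cl^\nu-l|x-y|/4\big)\le C\exp(C|x-y|^{-\kappa}).$$
Interior estimates give (b). In the same way, (c) follows from (5.6).

The integral in (d) equals $-\int K\Delta\chi_*\,dy$. By (5.5), up to a negligible error this is
$$\mathcal T[GL_1\chi_*](x)=\mathcal T[1](x)=1.\qquad∎$$

## 6. The kernel near the diagonal

The bound (b) allows very fast growth at the diagonal. We now show that $K$ grows only slightly faster than $|x-y|^{2-n}$ in a mean square sense.

### 6.1 Rescaling

Fix $\chi_0\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Write $x=X+rz/2$ and $y=X-rz/2$, and put
$$F=F_r(X,z)=\chi_0(X)\,r^{n-2}K(x,y),\qquad s(X,z)=\sigma_2(x)\sigma_1(y),\qquad\nabla^r=(\tfrac r2\nabla_X,\nabla_z).$$
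The function $s$ is bounded in $C^\alpha(\mathbb R^{2n})$, uniformly for $r\le1$. Also $r\nabla_x=\frac r2\nabla_X+\nabla_z$ and $r\nabla_y=\frac r2\nabla_X-\nabla_z$.

Let $R\ge4$ and $4\rho\le r\le1/(2R)$. Multiply the two equations in (a) by $\sigma_1(y)$ and $\sigma_2(x)$ respectively, and take their difference and their sum. On $\mathbb R^n\times\{1/4<|z|<R\}$ we obtain
$$\nabla_X\cdot(s\nabla_zF)+\nabla_z\cdot(s\nabla_XF)=\nabla_X\cdot f_X+\nabla_z\cdot f_z+g,\tag{6.1}$$
$$\nabla^r\cdot(s\nabla^rF)=\nabla^r\cdot f'+g'.\tag{6.2}$$

The sources $\mathbf f=(f_X,f_z,g,f',g')$ are supported in $|X|\le3$. Their $C^\alpha$ norms are at most $C_R$, and are negligible on $|X|<2$. To see this, note that apart from the errors in (a), they consist of terms in which a derivative falls on $\chi_0$. On $2\le|X|\le3$, the difference $G(x,y)-\Gamma_0(x-y)$ is harmonic in each variable and has bounded derivatives, by the maximum principle and interior estimates. So (c) shows that $r^{n-2}K$ is bounded there in $C^{1,\alpha}$ as a function of $(X,z)$.

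We use the norms
$$\|Y\|_{[a,b]}^2=\int_{a<|z|<b}\|Y(\cdot,z)\|_{H^{1/2}}^2\,dz,\qquad\|Y\|_{p,p'}=\|\langle D_X\rangle_m^p\langle D_z\rangle_m^{p'}Y\|_2 .$$
Let $J$ be the largest integer with $2^{-J}\ge4\rho$. For $2\le j\le J$ put
$$N_j=1+\|F_{2^{-j}}\|_{[1,2]}.$$
By scaling and by (b),
$$\|F_r\|_{[\lambda,2\lambda]}=\lambda^{2-n/2}\|F_{\lambda r}\|_{[1,2]},\qquad\log N_j\le C2^{\kappa j}.\tag{6.3}$$

### 6.2 Two weighted estimates

Let $\Phi=\phi(z)+\frac\mu2|X|^2$, with $\phi$ smooth and $0\le\mu\le1$. Let $\chi(z)\ge0$ be smooth and compactly supported in $\{1/4<|z|<R\}$. Put
$$w=e^{m\Phi}\chi F,\qquad\mathcal R=\|e^{m\Phi}|\nabla\chi|F\|_{\frac12,0}+\|e^{m\Phi}1_{\operatorname{supp}\chi}\mathbf f\|_{\frac12,0}.$$
Constants may depend on $\Phi$ and $\chi$, but not on $m$ or $r$. Since $w\in C_c^{1,\alpha}$, the norm $\|w\|_{\frac12,1}$ is finite.

**Lemma 6.1.** *For all $m\ge1$,*
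$$\|e^{m\Phi}\chi\nabla^rF\|_{\frac12,0}+\|w\|_{\frac12,1}\le C\big(m\|w\|_{\frac12,0}+\mathcal R\big).$$

*Proof.* Let $\omega=e^{m\Phi}\chi$. Testing (6.2) with $\omega^2F$ gives
$$\|\omega\nabla^rF\|_2\le C\big(\|(m\omega+e^{m\Phi}|\nabla\chi|)F\|_2+\|\omega f'\|_2+\|\omega g'\|_2\big).$$
Let $\delta_h$ act in $X$. The same inequality applies to $\delta_hF$, which solves
$$\nabla^r\cdot\big(s(X+h,z)\nabla^r\delta_hF\big)=\nabla^r\cdot\big(\delta_hf'-(\delta_hs)\nabla^rF\big)+\delta_hg'.$$
Square it and integrate against $|h|^{-n-1}dh$ over $|h|<1/m$. The term containing $\delta_hs$ contributes at most $Cm^{1-2\alpha}\|\omega\nabla^rF\|_2^2$, which the first inequality controls.

Finally, $|\delta_he^{m\Phi}|\le Cm|h|e^{m\Phi}$ for $|X|\le4$ and $|h|<1/m$. So the weights can be moved inside the differences in (4.1). This bounds the first term in the lemma. The product rule then bounds the second. ∎

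**Lemma 6.2.** *Let $\phi$ be radial, with strictly positive radial derivative on $1/4\le|z|\le5$. Let $\chi$ be supported in $1/2<|z|<4$. If $\mu>0$ is small enough, depending on $\phi$, then for all large $m$,*
$$\|w\|_{\frac12,1}\le Cm^{3/2}\mathcal R .$$

*Proof.* **Step 1: a Carleman estimate.** Put $\mathsf D_X=\nabla_X-m\mu X$ and $\mathsf D_z=\nabla_z-m\nabla\phi$. The operator
$$P=\mathsf D_X\cdot\mathsf D_z=e^{m\Phi}(\nabla_X\cdot\nabla_z)e^{-m\Phi}$$
has symmetric and skew parts
$$\mathsf S=\nabla_X\cdot\nabla_z+m^2\mu X\cdot\nabla\phi,\qquad\mathsf A=-m(\nabla\phi\cdot\nabla_X+\mu X\cdot\nabla_z).$$
Let $v\in C_c^\infty(B_4\times\{1/4<|z|<5\})$ be real, and let $\phi''$ denote the Hessian. Computing $[\mathsf S,\mathsf A]$ gives
$$\|Pv\|_2^2\ge\|\mathsf Av\|_2^2+m\int\phi''(\nabla_Xv,\nabla_Xv)+m\mu\|\nabla_zv\|_2^2+m^3\int\big(\mu|\nabla\phi|^2+\mu^2\phi''(X,X)\big)v^2 .$$

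Since $\phi$ is radial and increasing, its Hessian is positive in tangential directions. So there are $c_1,C_1>0$ with
$$\phi''(\xi,\xi)\ge c_1|\xi|^2-C_1(\nabla\phi\cdot\xi)^2 .$$
The definition of $\mathsf A$ gives
$$\|\nabla\phi\cdot\nabla_Xv\|_2^2\le2m^{-2}\|\mathsf Av\|_2^2+32\mu^2\|\nabla_zv\|_2^2 .$$
For $\mu\le1/(64C_1)$ and $m\ge2C_1$ all negative terms are absorbed, and $\|Pv\|_2^2\ge cm\|v\|_{H^1_m}^2$.

Apply this after the operator $Q=\lambda_{1/2}(D_X/m)\lambda_1(D_z/m)$, and absorb the error (4.4). By density,
$$m^{1/2}\|w\|_{\frac12,-1}\le C\|Pw\|_{-\frac12,-1}.\tag{6.4}$$

**Step 2: the rough coefficient.** Let $\mathcal P$ be the operator on the left of (6.1). By (4.3) in $\mathbb R^{2n}$,
$$e^{m\Phi}s_m^{-1}\mathcal P(\chi F)=2Pw+\mathsf D_X\cdot(b\mathsf D_zw)+\mathbf c_X\cdot\mathsf D_zw+\mathsf D_z\cdot(b\mathsf D_Xw)+\mathbf c_z\cdot\mathsf D_Xw .\tag{6.5}$$
We apply (4.2) for each fixed $z$:
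$$\|\mathsf D_X\cdot(b\mathsf D_zw)+\mathbf c_X\cdot\mathsf D_zw\|_{-\frac12,-1}\le Cm^{-1-\alpha}\|\mathsf D_zw\|_{\frac12,0},$$
$$\|\mathsf D_z\cdot(b\mathsf D_Xw)+\mathbf c_z\cdot\mathsf D_Xw\|_{-\frac12,-1}\le Cm^{-\alpha}\|\mathsf D_Xw\|_{-\frac12,0}.$$
Both right sides are at most $Cm^{-1-\alpha}\|w\|_{\frac12,1}$.

Next,
$$\mathcal P(\chi F)=\chi\mathcal PF+\nabla_X\cdot(sF\nabla\chi)+s\nabla\chi\cdot\nabla_XF .$$
Insert (6.1), and move $e^{m\Phi}s_m^{-1}$ inside the derivatives. The new coefficients have multiplier norm $O(m)$ in (4.2). Since
$$\|\nabla_{X,z}Y\|_{-\frac12,-1}+m\|Y\|_{-\frac12,-1}\le C\|Y\|_{\frac12,0},$$
the left side of (6.5) has $\|\cdot\|_{-\frac12,-1}$ norm at most $C\mathcal R$. So (6.4) gives
$$m^{1/2}\|w\|_{\frac12,-1}\le Cm^{-1-\alpha}\|w\|_{\frac12,1}+C\mathcal R .$$

**Step 3: absorption.** By Lemma 6.1 and the inequality $\|w\|_{\frac12,0}^2\le\|w\|_{\frac12,1}\|w\|_{\frac12,-1}$,
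$$\|w\|_{\frac12,1}\le Cm^2\|w\|_{\frac12,-1}+C\mathcal R\le Cm^{\frac12-\alpha}\|w\|_{\frac12,1}+Cm^{3/2}\mathcal R .$$
Since $\alpha>1/2$, the first term on the right is absorbed for large $m$. ∎

Lemma 6.2 requires no convexity of $\phi$. The next proof depends on this.

### 6.3 Doubling

**Lemma 6.3.** *We have $N_j\le CN_{j-1}$ for $3\le j\le J/2$.*

*Proof.* Let $L=1+2^{2\kappa+3}$. Choose $\phi$ as in Lemma 6.2, taking the values $-L-1,\ 0,\ \frac14$ at $|z|=\frac34,\ 1,\ 4$ respectively. Take $\mu\le1/32$, and take $\chi=1$ on $3/4\le|z|\le2$. For $r=2^{-j}$ with $3\le j<J$, we have
$$N_j\le1+C\|w\|_{\frac12,0},\qquad\mathcal R\le Cm^{1/2}\big(e^{-(L+3/4)m}N_{j+1}+e^{m/2}N_{j-1}\big).$$
By Lemma 6.2 there is $m_0\ge1$ such that
$$N_j\le e^{-Lm}N_{j+1}+e^mN_{j-1}\qquad\text{for all }m\ge m_0 .$$

Put $d_j=\log(N_j/N_{j-1})$, and suppose that $d_j\ge2m_0$. With $m=d_j/2$, the last term is at most $N_j/2$. Hence
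$$d_{j+1}\ge Lm-\log2\ge2^{2\kappa+2}d_j .$$
If this happened for some $j\le J/2$, iteration would give $\log N_J\ge d_J\ge2^{(\kappa+1)J}$. That contradicts (6.3), because $J$ is large when $\varepsilon$ is small. So $d_j<2m_0$ for $3\le j\le J/2$. ∎

### 6.4 The rescaled kernel is almost bounded

Put
$$a(X)=(\sigma_1(X)\sigma_2(X))^{1/2},\qquad V=aF,\qquad e=s-a^2,\qquad c_0=\tfrac14(\alpha-\tfrac12).$$
For $|z|\le R$ we have $\|e(\cdot,z)\|_\infty\le C_Rr^\alpha$ and $[e(\cdot,z)]_\alpha\le C$. Interpolate, and use (4.2) with $m=1$ and $\beta=\alpha-2c_0>1/2$. Multiplication by $e(\cdot,z)$ then has norm at most $C_Rr^{2c_0}$ on $H^{\pm1/2}$.

For a vector field $Y\in H^{1/2}$ we have
$$\nabla\cdot(a^2Y)+a^2\nabla\cdot Y=2a\nabla\cdot(aY)\quad\text{in }H^{-1/2}.$$
This is clear for smooth $a$. The general case follows from (4.2) by approximating $a$ in $C^\beta$. Taking $Y=\nabla_zF$, we can rewrite (6.1) as
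$$\nabla_X\cdot\nabla_zV=g_0+\nabla_z\cdot g_1,\qquad g_0=\frac{\nabla_X\cdot(f_X-e\nabla_zF)+g}{2a},\quad g_1=\frac{f_z-e\nabla_XF}{2a}.\tag{6.6}$$

Let $M_j=\max_{2\le i\le j}N_i$. Let $R=2^l$ with $l\ge0$, and $r=2^{-j}$ with $l+4\le j\le J/2-2$. By Lemma 6.3, (6.3), and Lemma 6.1 with $m=1$ and $\Phi=0$,
$$\|F\|_{[\frac14,8R]}+\|\nabla^rF\|_{[\frac12,4R]}\le C_RM_j .\tag{6.7}$$

**Lemma 6.4.** *We have $M_j\le C2^{c_0j}$ for $2\le j\le J/2-2$.*

*Proof.* Let $R=2^l\ge2$. For a $C^1$ function $u(z)$ and a unit vector $\theta$,
$$\int_{1<|z|<2}|u|^2\le\frac CR\int_{R<|z|<2R}|u|^2+CR\int_{1<|z|<2R}|\theta\cdot\nabla u|^2,\tag{6.8}$$
with $C$ absolute. To see this, consider the half-lines $z'\pm t\theta$, $t>0$, with $z'\perp\theta$ and $|z'|<2$. Along each of them $|z|$ increases. Each meets the three regions in (6.8) in intervals of length at most $2$, at least $R$, and at most $2R$ respectively. Apply the fundamental theorem of calculus on each half-line, and integrate in $z'$.

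Let $V^t$ be the mollification of $V$ in $z$ at a scale $t<1/4$. By (6.7),
$$\|V-V^t\|_{[1,2R]}\le C_R\,t\,M_j .$$
By (6.6) and (6.7), the norm of $\nabla_X\cdot\nabla_zV^t$ in $L^2(\{1<|z|<2R\};H^{-1/2})$ is at most $C_Rt^{-1}(1+r^{2c_0}M_j)$.

Take the Fourier transform in $X$, with dual variable $\xi$. Apply (6.8) to $u=\widehat{V^t}(\xi,\cdot)$ with $\theta=\xi/|\xi|$. Multiply by $|\xi|^2\langle\xi\rangle^{-1}$ and integrate in $\xi$. For $v$ supported in $B_3$ we have
$$\int|\xi|^2\langle\xi\rangle^{-1}|\hat v|^2\,d\xi\asymp\|v\|^2_{H^{1/2}},$$
because the bound $|\hat v|\le C\|v\|_2$ controls a small ball of frequencies.

By (6.3), $R^{-1/2}\|V\|_{[R,2R]}\le CR^{(3-n)/2}N_{j-l}\le CN_{j-l}$. We obtain
$$N_j\le C_2N_{j-l}+C_R\big(t+t^{-1}r^{2c_0}\big)M_j+C_Rt^{-1},$$
where $C_2\ge1$ does not depend on $R$.

Fix $l$ so that $4C_2\le2^{c_0l}$. Then fix $t$ so that $C_Rt\le1/4$. For $j$ beyond a fixed threshold, the coefficient of $M_j$ is at most $1/2$. Below that threshold, $N_j$ is bounded by (6.3). Taking maxima gives $M_j\le2C_2M_{j-l}+C$. Iteration gives $M_j\le C(4C_2)^{j/l}\le C2^{c_0j}$. ∎

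### 6.5 Proof of Theorem B

Take $j=\lfloor J/2\rfloor-2$, so that $r=2^{-j}\asymp\rho^{1/2}$. By (6.7) and Lemma 6.4,
$$\|F\|_{[1,2]}+\|\nabla^rF\|_{[1,2]}\le Cr^{-c_0}.\tag{6.9}$$
We write $\approx$ for equality up to $O(r^{c_0})$.

The function
$$p=a/\sigma_1-1=(\sigma_2/\sigma_1)^{1/2}-1$$
is bounded in $C^\alpha$ and supported in $\overline{B_1}$. Cutting off its Newtonian potential gives $\varphi\in C_c^{2,\alpha}(B_{3/2})$ with $\Delta\varphi=p$ on $B_1$ and $\|\varphi\|_{C^{2,\alpha}}\le C$. Fix $\zeta\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$. We compute
$$\mathcal I=\iint\Delta\varphi(X)\,\nabla_zV\cdot\nabla\zeta(z)\,dX\,dz$$
in two ways.

**First computation: the flux.** For fixed $x\in B_{3/2}$, test the $y$-equation in (a) with $\chi_*(y)-\zeta((x-y)/r)$. By (d), up to a negligible error,
$$\int\sigma_1(y)\,\nabla_yK\cdot\nabla_y\big[\zeta((x-y)/r)\big]\,dy=1 .$$
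Multiply by $(1+p(x))\Delta\varphi(x)$, whose integral is $\|p\|_2^2$, and integrate in $x$. Changing variables gives
$$\|p\|_2^2\approx\iint\frac{a(x)\sigma_1(y)}{\sigma_1(x)}\,\Delta\varphi(x)\,\big(\nabla_zF-\tfrac r2\nabla_XF\big)\cdot\nabla\zeta\,dX\,dz .$$

The coefficient in this integral is bounded in $C^\alpha$ and compactly supported in $X$, so it is bounded in $H^{1/2}$. By (6.9), the term containing $\nabla_XF$ is therefore $O(r^{1-c_0})$. The coefficient also equals $a(X)\Delta\varphi(X)+O(r^\alpha)$. Hence
$$\|p\|_2^2\approx\mathcal I.\tag{6.10}$$

**Second computation: the equations.** Let $\psi$ be supported in $B_{3/2}$ with $\|\psi\|_{C^\alpha}\le C$, and fix $\chi\in C_c^\infty(\{1<|z|<2\})$. We claim that
$$\iint\psi(X)\,\nabla_zV\cdot\nabla\chi(z)\,dX\,dz\approx0.\tag{6.11}$$
Let $\psi_r$ be the mollification of $\psi/a$ at scale $r$. Then $r|\nabla\psi_r|\le Cr^\alpha$ and $s\psi_r=a\psi+O(r^\alpha)$. Testing (6.2) with $\psi_r(X)\chi(z)$ and using (6.9) proves (6.11), since the sources are negligible on $|X|<2$.

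Now test (6.6) with
$$\sum_l\partial_l\varphi(X)\,\Delta_z(z_l\zeta).$$
This function is supported in $B_{3/2}\times\{1<|z|<2\}$, because $z_l\zeta$ is linear near $\overline{B_1}$. The right side of (6.6) contributes $O(r^{2c_0}r^{-c_0})$. Therefore
$$\sum_{i,l}\iint\partial_i\partial_l\varphi(X)\;\nabla_zV\cdot\nabla_z\big(\partial_i(z_l\zeta)\big)\,dX\,dz\approx0 .$$
Here $\partial_i(z_l\zeta)=\delta_{il}\zeta+z_l\partial_i\zeta$. The functions $z_l\partial_i\zeta$ are supported in the annulus, so their contributions are $\approx0$ by (6.11). What remains is $\mathcal I$. Thus $\mathcal I\approx0$.

With (6.10), this gives
$$\|p\|_2^2\le Cr^{c_0}\le C|\log\varepsilon|^{-c_0(1-\nu)/4}.$$
Since $p$ is bounded in $C^\alpha$, interpolation gives
$$\|\sigma_1-\sigma_2\|_\infty\le C\|p\|_\infty\le C\|p\|_2^{2\alpha/(2\alpha+n)}\le C|\log\varepsilon|^{-c}.$$
This proves Theorem B. ∎
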